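# The sharp codimension-two estimate for singular sets, and an L¹ curvature bound, under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a noncollapsed space with Ricci curvature bounded below, we prove that the volume deficit of $r$-balls has integral $O(r^2)$. This improves the Cheeger–Naber and Cheeger–Jiang–Naber estimates for the top quantitative stratum to $C\eta^{-1-\varepsilon}r^2$, where the exponents $1$ and $2$ are optimal. It also shows that cone angle defects are summable over the whole singular set. Finally, it gives the noncollapsed $L^1$ bound for Ricci curvature conjectured by Naber.

## 1. Introduction

Let $n\ge3$. Let $(Y,p)$ be a complete Riemannian $n$-manifold with
$$\operatorname{Ric}\ge-(n-1),\qquad \operatorname{Vol}B(p,1)\ge \mathrm v>0,$$
or a pointed Gromov–Hausdorff (GH) limit of such manifolds. The stratum $\mathcal S^k_{\eta,r}$ consists of the points $y$ such that, for all $s\in[r,1]$, the ball $B(y,s)$ has pointed GH distance at least $\eta s$ from the $s$-ball about the vertex of every cone $\mathbb R^{k+1}\times C(Z)$. Put $\mathcal S^k_\eta=\bigcap_r\mathcal S^k_{\eta,r}$. The whole singular set is $\bigcup_\eta\mathcal S^{n-2}_\eta$. We write $T_r$ for the $r$-neighborhood.

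### Previous results

Cheeger and Naber [CN13] proved
$$\operatorname{Vol}\big(T_r(\mathcal S^k_{\eta,r})\cap B(p,\tfrac12)\big)\le c(n,\mathrm v,\eta)\,r^{n-k-\eta}.$$
Cheeger, Jiang and Naber [CJN] improved the right side to $c(n,\mathrm v,\eta)r^{n-k}$. Their power of $r$ is optimal, but their constant comes with no rate in $\eta$. The estimates therefore cannot be summed over singularities of different strengths, and the whole singular set can have infinite $\mathcal H^{n-2}$-measure.

The integrated volume deficit of $r$-balls was studied by Kapovitch, Lytchak and Petrunin [KLP]. Bruè, Mondino and Semola [BMS] showed that it is $o(r)$ in our setting.

The corresponding infinitesimal problem is the noncollapsed form of a question of Yau [Na, Conjecture 2.18]: is $\int_{B(p,1)}|\operatorname{Ric}|\le C(n,\mathrm v)$? This is known under a lower sectional curvature bound [Pe]. It is also known for Kähler manifolds, by Jiang and Liu [JL], following [LS]. In general only $L^q$ bounds with $q<1$ were known, due to Jiang–Naber and Cucinotta–Mondino (see [JL]). Without noncollapsing the bound fails [HZ, Xu, Ch].

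### New results

Let $\operatorname{Vol}_{-1}(r)$ be the volume of a hyperbolic $r$-ball. Let $\Theta(y)=\lim_{r\to0}\operatorname{Vol}B(y,r)/\omega_nr^n$.

**Theorem A.** For $0<r\le1$,
$$\int_{B(p,1)}\Big(1-\frac{\operatorname{Vol}B(y,r)}{\operatorname{Vol}_{-1}(r)}\Big)\,dy\le C(n,\mathrm v)\,r^2 .$$

**Theorem B.** For all $\eta,r,\varepsilon\in(0,1)$ the following hold.

1. $\operatorname{Vol}\big(T_r(\mathcal S^{n-2}_{\eta,r})\cap B(p,\frac12)\big)\le C(n,\mathrm v,\varepsilon)\,\eta^{-1-\varepsilon}r^2$.
2. $\int_{B(p,1/2)}(1-\Theta)\,d\mathcal H^{n-2}\le C(n,\mathrm v)$, and $\mathcal H^{n-2}\big(\mathcal S^{n-2}_\eta\cap B(p,\frac12)\big)\le C(n,\mathrm v)\,\eta^{-1}$.
3. If $Y$ is one of the smooth manifolds, then $\int_{B(p,1)}|\operatorname{Ric}|\le C(n,\mathrm v)$.

No power smaller than $\eta^{-1}$ is possible in (1) or (2); see §7. By scaling, (3) answers Yau's question for manifolds with $\operatorname{Ric}\ge0$ and Euclidean volume growth. Our results concern the top stratum $k=n-2$. We do not improve [CJN] for smaller $k$.

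### Method

We first show that the volume deficit is linearly comparable to the Bochner energy of the best harmonic chart (§3). A Gauss–Bonnet argument on the two-dimensional fibers of a harmonic map then sums the deficits wherever that map is nondegenerate (§4). This is in the spirit of [Pe, St]. On almost Euclidean balls, a self-improving argument shows that $n-2$ coordinates stay nondegenerate at most points, when points are weighted by their deficit (§5). The neck decomposition of [CJN] gives the general case (§6).

## 2. The volume deficit

In §§2–6, $M$ is smooth and complete, with $\operatorname{Ric}\ge-\kappa g$ and $\kappa>0$. Radii are at most a dimensional multiple of $\kappa^{-1/2}$. Let $V_\kappa(r)$ be the volume of an $r$-ball in the space form with $\operatorname{Ric}=-\kappa g$. For $B=B(p,r)$ put
$$\delta(B)=\delta(p,r)=1-\frac{\operatorname{Vol}B}{V_\kappa(r)}+\kappa r^2,\qquad m(B)=r^{n-2}\delta(B).$$
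By Bishop–Gromov, $\delta$ increases with $r$. We write $aB=B(p,ar)$. For balls, $B(q,t)\subset B(p,r)$ means $d(p,q)+t\le r$.

**Lemma 2.1.** The function $D(p,r)=V_\kappa(r)-\operatorname{Vol}B(p,r)$ satisfies $D(q,r)\le D(p,r+d(p,q))$. In particular,
$$\delta(q,t)\le C(n)\,\delta(p,2r)\qquad\text{if } d(p,q)\le r\text{ and } t\le r .$$

*Proof.* Let $j(s,\xi)$ be the volume density in polar coordinates at $p$, extended by zero past the cut locus. Let $j_\kappa(s)\ge j(s,\xi)$ be the model density. For a smooth nonincreasing $\chi$ vanishing on $[0,\infty)$, put
$$F(p,t)=\int_{S_pM}\int_0^\infty\chi(s-t)(j_\kappa-j)\,ds\,d\xi .$$
This is a function of $t$ minus $\int_M\chi(d(p,y)-t)\,dy$. Since $\int\xi\,d\xi=0$,
$$\nabla_pF=\iint\chi'(s-t)\,\xi\,(j-j_\kappa)\,ds\,d\xi .$$
Hence $|\nabla_pF|\le\partial_tF$. Integrate along a geodesic and let $\chi\to1_{(-\infty,0)}$. ∎

**Conventions for §§3–5.** Constants $c,C$ depend only on $n$, and subscripts show any further dependence. The letter $\Lambda$ denotes a dimensional power of $2$, which may increase from one statement to the next. Every statement about a ball $B=B(p,r)$ assumes that $\delta(\Lambda B)$ is *small*. Here small means below a threshold depending on $n$ and on the parameters in the statement. By Lemma 2.1 and [CC], all balls involved are then GH close to Euclidean balls.

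We use the following standard tools:

- Sobolev–Poincaré inequalities, Moser's Harnack inequality and Green function bounds;
- the Cheng–Yau gradient estimate;
- cutoff functions with bounded gradient and Laplacian;
- local uniform and $W^{1,2}$ subconvergence of bounded harmonic functions under GH convergence.

## 3. Harmonic charts

Put
$$e(f,f')=\langle\nabla^2f,\nabla^2f'\rangle+(\operatorname{Ric}+\kappa g)(\nabla f,\nabla f'),\qquad e(f)=e(f,f)\ge0 .$$
Harmonic functions satisfy
$$\tfrac12\Delta\langle\nabla f,\nabla f'\rangle=e(f,f')-\kappa\langle\nabla f,\nabla f'\rangle,\tag{3.1}$$
$$\sup_{B/2}|\nabla f|^2+r^2\operatorname{avg}_{B/2}e(f)\le C\operatorname{avg}_B|\nabla f|^2.\tag{3.2}$$
For a map $u=(u^a)$, let $A_u=(\langle\nabla u^a,\nabla u^b\rangle)$ and $e(u)=\sum_a e(u^a)$.

Let $V$ be a $k$-dimensional space of functions harmonic near $\bar B$, modulo constants. A basis $u$ is *normalized* on $B$ if $\operatorname{avg}_BA_u=I$. Using such a basis, set
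$$E(V,B)=\kappa r^2+r^2\operatorname{avg}_Be(u),\qquad s_k(B)=\min\Big\{1,\inf_{\dim V=k}E(V,B)\Big\}.$$
The Poincaré inequality gives
$$\operatorname{avg}_B|A_u-I|\le C\sqrt{E(V,B)}.\tag{3.3}$$
Suppose $B'\subset B$ has radius at least $\sigma r$. If $E(V,B)$ is small, the averages of $A_u$ on $B$ and $B'$ nearly agree, so $E(V,B')\le C_\sigma E(V,B)$. In all cases $s_k(B')\le C_\sigma s_k(B)$.

Call $q_0,\dots,q_k\in B$ *$\sigma$-independent* if, under a GH approximation to a Euclidean ball, each lies at distance at least $\sigma r$ from the affine span of its predecessors. The next lemma is a volume version of the sharp cone-splitting theorem of [CJN].

**Lemma 3.1.** For $\sigma$-independent points,
$$s_k(B)\le C_\sigma\sum_{i=0}^k\big(\delta(q_i,8r)-\delta(q_i,4r)\big).$$
In particular $s_k(B)\le s_n(B)\le C\delta(16B)$ for $k\le n$.

*Proof.* Take $r=1$. Fix $q=q_i$, and put $d=d(q,\cdot)$ and $\eta=\delta(q,8)-\delta(q,4)\ge\kappa$. The measure $\omega=n+\kappa d^2-\Delta(d^2/2)$ is nonnegative. For almost every $t\in[4,8]$,
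$$\omega(B(q,t))\le C\kappa+n\operatorname{Vol}B(q,t)-t\,\partial_t\operatorname{Vol}B(q,t)\le C\,\partial_t\delta(q,t).$$
Hence $\omega(B(q,4))\le C\eta$.

Solve $\Delta b=n$ on $B(q,4)$ with $w=d^2/2-b\in W_0^{1,2}$. The standard estimate for measure data gives $\int(|w|+|\nabla w|)\le C\eta$. Also $|\nabla b|\le C$ on $B(q,3)$. There the function $P=|\nabla b|^2/2-b$ satisfies
$$|P|\le C|\nabla w|+|w|,\qquad \Delta P=|\nabla^2b-g|^2+\operatorname{Ric}(\nabla b,\nabla b).$$
Integrating against a cutoff gives
$$\int_{B(q,2)}|\nabla^2b-g|^2+(\operatorname{Ric}+\kappa g)(\nabla b,\nabla b)\le C\eta .$$

The functions $b_i-b_0$ are harmonic, and $\int_Be(b_i-b_0)\le C(\eta_0+\eta_i)$. They are $L^1$-close to $(d(q_i,\cdot)^2-d(q_0,\cdot)^2)/2$. By independence and the Poincaré inequality, their averaged Gram matrix is at least $c_\sigma I$. ∎

A harmonic map $x:B\to\mathbb R^n$ is a *chart of size $E$* if
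$$\kappa r^2+r^2\operatorname{avg}_Be(x)+\big(\operatorname{avg}_B|A_x-I|\big)^2\le E.$$
Sizes are always assumed small. As $E$ and $\delta(\Lambda B)$ tend to zero, rescaled and centered charts subconverge locally uniformly to Euclidean isometries.

**Lemma 3.2.** Let $0<\tau<1/100$.

(a) Two charts $x,y$ of size $E$ on $B$ satisfy $\sup_{B/4}|\nabla(x-Oy)|\le C\sqrt E$ for some orthogonal matrix $O$.

(b) Let $x$ be a chart on $B$, and let $f$ be harmonic with $|\nabla f|\le1$. There is a linear $\ell$ with $|\ell|\le C$ and $|\nabla(f-\ell\circ x)|\le C\tau$ on $\tau B$.

(c) If $\dim X=n$ and $E(X,B)$ is small, then $E(X,\tau B)\le C\tau^2E(X,B)+C_\tau\delta(16B)$.

*Proof.* (a) On $B/2$ the gradients are bounded. By Poincaré, the matrix $\langle\nabla x^a,\nabla y^b\rangle$ is within $C\sqrt E$ of its mean $O$ in averaged $L^2$, and $A_y$ is within $C\sqrt E$ of $I$. Moreover $A_y\ge I/2$ off a set of relative volume $CE$. So $\nabla(x-Oy)$ has averaged $L^2$ norm at most $C\sqrt E$. Thus $O$ is within $C\sqrt E$ of an orthogonal matrix, and (3.2) applies.

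(b) This follows by compactness from Taylor's theorem for Euclidean harmonic functions and the gradient estimate.

(c) Let $x$ be a normalized basis, and let $y$ be a chart of size $Cs_n(B)\le CE(X,B)$. By (a) and (b), $x=\ell\circ y+f$, with $|\ell|\le C$ and $|\nabla f|^2\le C\tau^2E(X,B)$ on $2\tau B$. Apply (3.2) to $f$, and use Lemma 3.1. ∎

The next lemma is a linear form of the transformation and Reifenberg theorems of [CN15, CJN]. For part (c), compare [BBP].

**Lemma 3.3.** Let $x$ be a chart of size $E$ on $4B$, with span $X$ and Gram matrix $A$. Put $\theta=\delta(\Lambda B)$.

(a) For $q\in2B$ and $t\le r$ we have $E(X,B(q,t))\le C(E+\theta)$. Also
$$\sum_{j=0}^JE(X,B(q,2^{-j}r))\le C\Big(E+\theta+\sum_{j=0}^J\delta(q,2^{-j}r)\Big).$$

(b) The map $x$ is a diffeomorphism from $B$ onto a set containing the Euclidean $r/2$-ball about $x(p)$. If $f$ is harmonic on $2B$ with $|\nabla f|\le1$, its coordinate derivatives satisfy $|\partial f|\le C$ on $B$.

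(c) Given $P<\infty$, we have $\operatorname{avg}_B|A^{-1}|^P\le C_P$.

*Proof.* For (a), iterate Lemma 3.2(c) with a fixed dyadic $\tau$ such that $C\tau^2\le\frac12$.

(b) Fix $\tau$ with $C\tau\le\frac14$ in Lemma 3.2(b). By (a) and (3.3), the matrices $T_i$ normalizing $x$ on $B(q,\tau^ir)$ satisfy $|T_i|\le2^{i+1}$. So no nonconstant function in $X$ has a critical point at $q$.

A normalized basis is a GH approximation at every scale. Hence $x$ is injective, and the statement about its image follows because $x$ is open.

Iterating Lemma 3.2(b) at $q$ gives $f=\sum_{i<I}\ell_i\circ x+f_I$, with $|\ell_i|\le C2^{-i}$ and $|\nabla f_I(q)|\le4^{-I}$. Thus $|\partial f(q)|\le C$.

(c) Put $U_t=\{q\in B:\det A(q)<t\}$ and $\epsilon=\sqrt{E+\theta}$. Then $U_{1/2}$ has relative volume at most $C\epsilon$. For $t\le\frac12$, each point of $U_t$ is the center of a small ball $B'$ such that $U_t$ occupies exactly half of $B'\cap B$.

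By (a) and (3.3), $\det A$ is within a factor $3/2$ of a constant on $5B'$, off a set of relative volume $C\epsilon$. Hence $\operatorname{Vol}(U_{t/4}\cap5B')\le C\epsilon\operatorname{Vol}B'$. Vitali's lemma gives $\operatorname{Vol}U_{t/4}\le C\epsilon\operatorname{Vol}U_t$. Iterate, and use $A\le CI$. ∎

**Quadratic errors.** In the setting of Lemma 3.3, with $r$ comparable to $1$, put $h=A-I$. For a large dimensional $N$ let
$$Q=\int_B(1+|A^{-1}|)^N\,|h|\,\big(|h|+|\nabla^2x|\big).$$
The Sobolev inequality gives $\|h\|_{L^{2n/(n-2)}(B)}\le C\sqrt E$. By interpolation, Hölder's inequality and Lemma 3.3(c),
$$Q\le CE,\qquad\text{and}\qquad Q=o(E)\ \text{ if }\ \|h\|_{L^1(B)}=o(\sqrt E).\tag{3.4}$$

In the chart, $d\mathrm{vol}=(\det A)^{-1/2}dx$ and $\Delta=A^{ab}\partial_a\partial_b$. Harmonicity says that $\partial_a\big((\det A)^{-1/2}A^{ab}\big)=0$. Write $\Delta_0$ for the Euclidean Laplacian. For each fixed test function $\psi$ in the chart, these facts and (3.1) give
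$$\int h^{ab}\Delta_0\psi\,dx=2\int\psi\,e(x^a,x^b)\,d\mathrm{vol}+O(Q+\kappa),\tag{3.5}$$
$$\int\big(h^{ab}-\tfrac12(\operatorname{tr}h)I^{ab}\big)\partial_a\psi\,dx=O(Q).\tag{3.6}$$

**Lemma 3.4.** We have $\delta(B)\le Cs_n(\Lambda B)$.

*Proof.* Scale so that $r=\frac14$. Take a chart of size $E\le Cs_n(\Lambda B)$ on a large ball, with $x(p)=0$, and identify points with their coordinates. Let $\chi(t)=(1-t)_+^2$. Let $\varphi\ge0$ be smooth, of integral one, and supported in $\{|q|<\frac18\}$.

Comparison with straight segments gives
$$d(q,q+\xi)^2\le|\xi|^2+\int_0^1(A^{-1}-I)_{q+t\xi}(\xi,\xi)\,dt\qquad(|\xi|\le1).$$
Since $\chi$ is convex and nonincreasing, it follows that
$$\int\varphi(q)\int_M\chi(d(q,y)^2)\,d\mathrm{vol}(y)\,dq\ge\int\chi(|\xi|^2)\,d\xi-L(h)-CQ,$$
where
$$L(h)=\iint\varphi(q)\Big[\tfrac12\chi(|\xi|^2)\operatorname{tr}h_{q+\xi}+\chi'(|\xi|^2)\int_0^1h_{q+t\xi}(\xi,\xi)\,dt\Big]d\xi\,dq .$$
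Integration by parts shows $L(I)=0$. A change of variables gives $L(h)=\iint\varphi(q)\langle\omega(\xi),h_{q+\xi}\rangle$, where
$$\omega(\xi)=a(|\xi|)I+b(|\xi|)\frac{\xi\otimes\xi}{|\xi|^2}$$
is supported in the unit ball and satisfies $|\omega|\le C|\xi|^{1-n}$.

Let $F$ be radial and supported in the unit ball, with $F'(t)/t=-\int_t^1b(s)\,ds/s$. Then $F\in W^{2,1}$ and $\omega=\partial^2F+wI$, with $w$ radial and integrable. Since $L(I)=0$, we have $\int w=0$. By Newton's theorem, $\varphi*w=\Delta_0W$ for a smooth $W$ supported in $\{|q|\le2\}$. Thus
$$L(h)=\int h^{ab}\partial_a\partial_b(\varphi*F)+(\operatorname{tr}h)\Delta_0W .$$
By (3.6) and then (3.5), $L(h)=O(E)$.

The layer-cake formula now gives $\int\varphi(q)D(q,\frac12)\,dq\le CE$. By Lemma 2.1, $D(p,\frac14)\le CE$. ∎

**Lemma 3.5.** There is a dimensional power of two $\lambda\ge2$ with the following property. Given $\sigma\in(0,1)$, some ball $B'$ of radius $\sigma r$ centered in $\frac\lambda2B$ satisfies $\delta(B)\le C_\sigma\delta(B')$.

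*Proof.* By Lemmas 3.1 and 3.4 it suffices to show $s_n(B)\le C_\sigma E$, where $E$ is the supremum of $s_n$ over balls of radius $\sigma r$ centered in $10\sqrt nB$.

Take $r=1$. Using a GH approximation, choose points $q_k$ corresponding to a cubical grid of mesh $c\sigma$ in $[-4,4]^n$. Choose charts $y_k$ of size $CE$ on $B(q_k,\sigma)$. By Lemma 3.2(a), adjacent charts agree on $B(q_k,\sigma/8)$ up to a Euclidean motion and an error $C_\sigma\sqrt E$. The product of these motions around a grid square is therefore within $C_\sigma\sqrt E$ of the identity.

Squares generate all loops in the grid. After aligning the charts along a spanning tree, we thus have $|y_k-y_l|\le C_\sigma\sqrt E$ on $B(q_k,\sigma/8)$ for all adjacent $k,l$.

Take a partition of unity $\varphi_k$ at the scale of the mesh, with $|\nabla\varphi_k|+|\Delta\varphi_k|\le C_\sigma$. Then $y=\sum\varphi_ky_k$ satisfies $|\Delta y|\le C_\sigma\sqrt E$. Its harmonic replacement on $2B$ differs from $y$, and hence locally from each $y_k$, by at most $C_\sigma\sqrt E$. By the gradient estimate and (3.2), the replacement is a chart of size $C_\sigma E$ on $B$. ∎

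## 4. A Gauss–Bonnet inequality

Let $u$ be a submersion to $\mathbb R^{n-2}$, and put $J=(\det A_u)^{1/2}$. For a local orthonormal frame $N_1,N_2$ of $\ker du$, define
$$Z=J\sum_{i=1}^2\big(\nabla_{N_i}N_i-(\operatorname{div}N_i)N_i\big),\qquad \mathcal K_u=\operatorname{div}Z .$$
Changing the sign of $N_i$ does not change $Z$. Rotating the frame by an angle $\vartheta$ adds
$$2J\big(N_1(\vartheta)N_2-N_2(\vartheta)N_1\big).$$
This field is dual to the closed form $\pm2\,du^1\wedge\dots\wedge du^{n-2}\wedge d\vartheta$, so it is divergence free. Hence **$\mathcal K_u$ does not depend on the frame**. Also $\mathcal K_{Tu}=|\det T|\,\mathcal K_u$ for constant invertible $T$.

Suppose $x=(u,x^{n-1},x^n)$ is a chart as in (3.4), and put $X_a=\nabla x^a$. Gram–Schmidt gives a frame $N_i=X_i+\gamma_{ia}X_a$, now indexed by $i=n-1,n$. Up to powers of $1+|A^{-1}|$, we have $|\gamma|\le C|h|$ and $|\nabla\gamma|\le C|\nabla^2x|$. Since $\operatorname{div}X_a=0$,
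$$Z=\sum_i\Big(\tfrac12\nabla|X_i|^2+X_i(\gamma_{ia})X_a-X_a(\gamma_{ia})X_i\Big)$$
up to an error of $L^1$ norm $CQ$. Up to another such error, the last two terms are the divergence of the bivector $\gamma_{ia}X_i\wedge X_a$. The divergence of a bivector is divergence free. So for compactly supported Lipschitz $\varphi$,
$$\int\varphi\,\mathcal K_u=\int\varphi\,\big(e(x^{n-1})+e(x^n)\big)+O\big((Q+\kappa)\|\varphi\|_{W^{1,\infty}}\big).\tag{4.1}$$

In general the error in (4.1) is as large as the main term. The next lemma removes it by improving the chart.

**Lemma 4.1.** There is a dimensional power of two $\Lambda_1$ with the following property. Put $B^*=\Lambda_1^2B$ and $\theta=\delta(B^*)$, and let $\varepsilon,\tau\in(0,1)$ and $L\ge1$.

Let $u:B^*\to\mathbb R^{n-2}$ be harmonic and normalized, with $s=E(\operatorname{span}u,B^*)$ small. Then $u$ is a submersion on $3\Lambda_1B$. If $0\le\varphi\le1$ is supported in $2\Lambda_1\bar B$ and $r|\nabla\varphi|\le L$, then
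$$r^{2-n}\int\varphi\,\mathcal K_u\ge c\Big(\inf_{\Lambda_1B}\varphi\Big)\delta(B)-\varepsilon\theta-C_{\varepsilon,L}\,s.\tag{4.2}$$
Moreover,
$$\delta(\tau B)\le C\tau^2\theta+C_\tau\,s_{n-1}(B^*).\tag{4.3}$$

*Proof.* Take $r=1$. We work on a large dimensional multiple of $\Lambda_1B$, shrinking it finitely many times. For large $\Lambda_1$, all the required enlargements lie in $B^*$.

Let $V$ have dimension $k\in\{n-2,n-1\}$, with $s=E(V,B^*)$ small. Lemma 3.1 supplies an $n$-dimensional space with energy at most $C\theta$. It contains $n-k$ orthonormal functions that are orthogonal to $V$ for the Dirichlet form. They complete a normalized basis of $V$ to a chart $x$ of size $C(\theta+s)$. This proves the submersion claim. By (4.1) and (3.4), the left side of (4.2) is $O(L(\theta+s))$.

Consequently, if (4.2) or (4.3) fails, it fails along a sequence with $\theta\to0$ and $s/\theta\to0$. Here $k=n-2$ or $k=n-1$ respectively. Note that $\kappa\le s$.

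*Claim. The last $n-k$ coordinates can be changed so that the chart still has size $C\theta$ and $Q=o(\theta)$.*

By Lemma 3.3(c), $h/\sqrt\theta$ is bounded in the Euclidean $W^{1,3/2}$ norm of the chart. A subsequence converges weakly in that space, and strongly in $L^1$, to some $H$. By (3.5) and (3.6),
$$\Delta_0H=0,\qquad\partial_aH^{ab}=\tfrac12\partial_b\operatorname{tr}H.\tag{4.4}$$
Put $\Gamma^c_{ab}=\frac12(\partial_aH^{bc}+\partial_bH^{ac}-\partial_cH^{ab})$. The identity
$$2\nabla^2x^c(X_a,X_b)=X_aA^{bc}+X_bA^{ac}-X_cA^{ab}$$
shows that $\Gamma^c_{ab}$ is the weak limit of $\theta^{-1/2}\nabla^2x^c(X_a,X_b)$. Since $s=o(\theta)$, we get $\Gamma^c=0$ for $c\le k$. By (3.3), $H^{ab}=0$ for $a,b\le k$.

The linearized curvature tensor $\partial_a\Gamma^c_{bd}-\partial_b\Gamma^c_{ad}$ has the usual curvature symmetries. It therefore vanishes whenever an index is at most $n-2$. By (4.4) its Ricci contraction is zero, so the one remaining component vanishes too.

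Hence $\Gamma^c=\partial^2f^c$, where $f^c=0$ for $c\le k$. Each $f^c$ is harmonic by (4.4). After adding linear functions to the $f^c$ with $c>k$, we have $H^{ab}=\partial_af^b+\partial_bf^a$.

Now $\Delta(f\circ x)=h^{ab}\partial_a\partial_bf\to0$ in $L^2$. So the harmonic replacement $\tilde f$ of $f\circ x$ differs from it by $o(1)$ in $W^{1,2}$. On a smaller ball, $\tilde f$ has bounded gradient and bounded $\int e(\tilde f)$, by (3.2). The map $x'=x-\sqrt\theta\,\tilde f$ is thus a chart of size $C\theta$, and $\|A_{x'}-I\|_{L^1}=o(\sqrt\theta)$. The claim follows from (3.4).

For $k=n-2$, formula (4.1) now reads
$$\int\varphi\,\mathcal K_u=\int\varphi\,e(x')+o(\theta).$$
Lemma 3.4 gives $\int_{\Lambda_1B}e(x')\ge c\,\delta(B)-o(\theta)$. So (4.2) holds along the sequence, a contradiction.

For $k=n-1$, let $\bar e^{ab}$ be a weak limit of the measures $\theta^{-1}e(x'^a,x'^b)\,d\mathrm{vol}$ in the chart $x'$. Only $\bar e^{nn}$ can be nonzero. By (3.5), (3.6) and the claim,
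$$\partial_a\big(\bar e^{ab}-\tfrac12(\operatorname{tr}\bar e)I^{ab}\big)=0.$$
Thus $\bar e^{nn}$ is a constant multiple of Lebesgue measure, and the constant is at most $C$. Lemma 3.4 gives $\delta(\tau B)\le(C\tau^2+o(1))\theta$, again a contradiction. ∎

We now sum (4.2) over a Whitney cover.

**Proposition 4.2.** Let $\rho>0$ be $(10\Lambda)^{-1}$-Lipschitz, and put $B_y=B(y,\rho(y))$. Let $0\le\psi\le1$ have compact support, with $\rho|\nabla\psi|\le1$. Choose a maximal set $W\subset\operatorname{supp}\psi$ such that the balls $\frac1{10}B_y$ are disjoint. Put
$$W_\partial=\{y\in W:\psi\not\equiv1\text{ on }\Lambda B_y\}.$$
Let $u$ be a harmonic map to $\mathbb R^{n-2}$ on $U=\bigcup_W\Lambda B_y$. Suppose that, for every $y\in W$,
$$aI\le\operatorname{avg}_{\Lambda B_y}A_u\le a^{-1}I,$$
and that $\delta(\Lambda B_y)+E(\operatorname{span}u,\Lambda B_y)$ is small, depending on $a$. Then
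$$\sum_Wm(B_y)\le C_a\Big(\Big|\int\psi\,\mathcal K_u\Big|+\sum_{W_\partial}m(\Lambda B_y)+\int_U(e(u)+\kappa)\Big).$$

*Proof.* The balls $\frac14B_y$ cover $\operatorname{supp}\psi$. The balls $\Lambda B_y$ have bounded overlap, and intersecting ones have comparable radii.

Let $\chi_y$ be a Lipschitz cutoff equal to $1$ on $\Lambda_1B_y$ and vanishing outside $2\Lambda_1B_y$. Put $\varphi_y=\psi\chi_y/\max(1,\sum\chi_{y'})$. Then $\sum\varphi_y=\psi$. For $y\notin W_\partial$ we have $\varphi_y\ge c$ on $\Lambda_1B_y$.

Normalizing $u$ on $B_y^*$ multiplies $\mathcal K_u$ by a factor between $c_a$ and $C_a$. Summing (4.2) therefore gives
$$\sum_{W\setminus W_\partial}m(B_y)\le C_a\Big|\int\psi\,\mathcal K_u\Big|+C_a\varepsilon\sum_Wm(B_y^*)+C_{a,\varepsilon}\int_U(e(u)+\kappa).$$

For $y\notin W_\partial$, Lemma 3.5 bounds $m(B_y^*)$ by $Cm(B')$, where $B'$ has radius $\rho(y)/10$ and is centered in $\Lambda B_y\subset\operatorname{supp}\psi$. By Lemma 2.1, $m(B')\le Cm(B_{y'})$ for a nearby $y'\in W$. Each $y'$ is used boundedly often. For small $\varepsilon$, these terms are absorbed. ∎

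## 5. Almost Euclidean balls

**Theorem 5.1.** There is $\theta_0(n)>0$ such that $\delta(B)\le\theta_0$ implies
$$\int_{B/2}\delta(y,t)\,dy\le Ct^2m(B)\qquad(0<t\le r/2).$$

A *packing* of $B$ is a finite family of balls $B_i$ such that the balls $\lambda B_i\subset B$ are disjoint. Let $\mathcal P(B)$ be the supremum of $\sum m(B_i)$ over all packings. The main step is that any bound for $\mathcal P$ improves itself.

**Proposition 5.2.** Let $K\ge1$ and $B=B(p,1)$. Suppose that $\theta=\delta(\Lambda B)$ is small, depending on $K$, and that
$$\mathcal P(B')\le Km(2B')\qquad\text{whenever }2B'\subset\Lambda B.\tag{H}$$
Then $\mathcal P(B)\le C\theta$, with $C$ independent of $K$.

*Proof of Theorem 5.1 from Proposition 5.2.* We show that, for a dimensional $K$, we have $\mathcal P(B')\le Km(2B')$ whenever $2B'\subset\frac34B$.

Uniformly on compact sets, $\delta(y,t)/t^2$ converges as $t\to0$ to a continuous function that is at least $\kappa>0$. So the claim holds, with a dimensional constant, for all sufficiently small radii.

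Assume the claim for radii at most $R$, and let $B'$ have radius $r'\le2R$. Choose boundedly many balls $B''$ of radius $r'/(4\Lambda)$, centered in $B'$, whose halves cover $B'$. Each $B''$ satisfies (H). If $\theta_0$ is small depending on $K$, then
$$\mathcal P(B'')\le Cm(\Lambda B'')\le Cm(2B').$$
In a packing of $B'$, each ball of radius at most $cr'$ has its $\lambda$-dilate inside some $B''$. There are boundedly many other balls, and each contributes at most $Cm(2B')$. Hence $\mathcal P(B')\le C_*m(2B')$, with $C_*$ independent of $K$. Choosing $K\ge C_*$, and then $\theta_0$, closes the induction.

For $t\le cr$, take a maximal $t$-separated set $\{y_i\}$ in $B/2$. By Lemma 2.1,
$$\int_{B/2}\delta(y,t)\,dy\le Ct^2\sum_i m(B(y_i,2t)).$$
These balls split into boundedly many packings of balls $B'$ as above. For $t\ge cr$, use Lemma 2.1 directly. ∎

We need a variant of the avalanche principle of Goldstein and Schlag [GS].

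**Lemma 5.3.** Let $T_i:H_i\to H_{i+1}$, for $0\le i\le N$, be linear contractions of inner product spaces, and let $T_{N+1}=\mathrm{id}$. Suppose that for $i<N$ the map $T_i$ multiplies $(k+1)$-dimensional volumes by at most $1/100$. Suppose there are $k$-dimensional subspaces $V_i\subset H_i$ on which
$$\|T_{i+1}T_if\|^2\ge(1-a_i)\|f\|^2\qquad(0\le i\le N).$$
If $\sum a_i\le a_*(k)$, then $\|T_N\cdots T_0f\|\ge\frac12\|f\|$ on $V_0$.

*Proof.* We may assume $N\ge1$. The form $|f|_i^2=\|f\|^2-\|T_if\|^2$ is nonnegative.

Let $i<N$, and let $q\perp V_i$ be a unit vector. By Cauchy–Schwarz for this form, the projection of $T_iq$ on $T_iV_i$ has norm at most $2\sqrt{a_i}$. The volume hypothesis bounds the normal component. Hence $\|T_iq\|\le\frac14$ and $|q|_i\ge\frac34$.

Write the image in $H_i$ of a unit vector of $V_0$ as $p_i+q_i$, with $p_i\in V_i$ and $q_i\perp V_i$. For $i+1<N$, decompose $T_ip_i=p'+q'$ in the same way. Then
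$$\tfrac34\|q'\|\le|q'|_{i+1}\le|T_ip_i|_{i+1}+|p'|_{i+1}\le\sqrt{a_i}+\sqrt{a_{i+1}}.$$
So $\|q_{i+1}\|\le\frac14\|q_i\|+2\sqrt{a_i}+2\sqrt{a_{i+1}}$. Since $q_0=0$, we get $\sum_{i<N}\|q_i\|^2\le C\sum a_i$.

The squared norm lost at a step $i<N-1$ is at most $2a_i+2\|q_i\|^2$. The same bound with $i=N-1$ holds for the last two steps together. The total loss is at most $C\sum a_i$. ∎

### Proof of Proposition 5.2

Put $r_j=2^{-j}$ and $s(y,r)=s_{n-2}(B(y,r))$. The latter is upper semicontinuous in $y$.

**Step 1. A Carleson estimate.** We prove
$$\sum_{j\ge-3}r_j^{-2}\int_{2B}\delta(y,r_j)\,s(y,r_j)\,dy\le C_K\theta^2.\tag{5.1}$$
Fix $J$, and let $I$ be the sum over $j\le J$. We first construct a measure that dominates the deficit at each of these scales.

For $-3\le j\le J$, consider the balls of radius $2r_j$ centered at a maximal $r_j$-separated subset of $2B$. Examine them in order of increasing radius. Select a ball $B'$ if
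$$\sum m(B'')\le m(B'),$$
where the sum is over previously selected $B''$ with $\lambda B''\cap\lambda B'\ne\emptyset$. Spread mass $m(B')$ uniformly over each selected ball $B'$. Let $\mu$ be the resulting measure, and let $\mu_j$ be the part coming from radii at most $2r_j$.

Any family of selected balls has a subfamily with disjoint $\lambda$-dilates that carries at least half its mass. To find it, choose greedily in reverse order of selection. Hence (H) gives $\mu(M)\le CK\theta$.

There are also dimensional powers of two $L_1<L_2$ such that, for $y\in2B$, $r=r_j$, $z\in B(y,L_1r)$ and $\tau<1$,
$$\mu_j(B(y,L_1r))\ge c\,r^{n-2}\delta(y,r),\qquad \mu_j(B(z,\tau r))\le CK(\tau r)^{n-2}\delta(y,L_2r).\tag{5.2}$$
For the first bound, a net ball containing $B(y,r)$ was either selected or rejected because more mass was already nearby. For the second, (H) controls the selected balls of radius at most $\tau r$. For each dyadic radius $t\in[\tau r,2r]$, boundedly many balls meet $B(z,\tau r)$. Each contributes at most $C\delta(y,L_2r)t^{n-2}(\tau r/t)^n$, and these terms sum geometrically.

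Suppose $\delta(y,r)\ge\varepsilon\delta(y,L_2r)$, and take $\tau=c\varepsilon/K$. Under a GH approximation, the $\tau r$-neighborhood of an affine $(n-3)$-plane in $B(y,L_1r)$ is covered by $C\tau^{3-n}$ balls of radius $\tau r$. By (5.2), it carries at most a quarter of $\mu_j(B(y,L_1r))$.

Put $\eta_j(q)=\delta(q,8L_1r)-\delta(q,4L_1r)$. At least half of the mass in this ball lies where $\eta_j$ is at most twice its $\mu_j$-mean. So we can successively choose $n-1$ such points that are $c\tau$-independent, and apply Lemma 3.1.

Including the case $\delta(y,r)<\varepsilon\delta(y,L_2r)$, we obtain
$$\delta(y,r)s(y,r)\le C\varepsilon\,\delta(y,L_2r)s(y,L_2r)+C_{\varepsilon,K}\,r^{2-n}\int_{B(y,L_1r)}\eta_j\,d\mu .$$
Multiply by $r^{-2}$, integrate in $y$, and sum over $j$. Since $\sum_j\eta_j\le C\theta$,
$$I\le C\varepsilon(I+\theta^2)+C_{\varepsilon,K}\theta^2 .$$
A small dimensional $\varepsilon$ gives (5.1).

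**Step 2. Monotone norms.** Fix $q\in B$. Put
$$B_j=B(q,r_j),\qquad\delta_j=\delta(B_j)\le C\theta,\qquad t_j=\sum_{0\le i<j}\delta_i.$$
We use $t_j$ as a time parameter. On the space $H_j$ of functions harmonic near $\bar B_j$, modulo constants, define
$$\|f\|_j^2=|\nabla f(q)|^2+\sum_{i\ge j}r_i^{2-n}\int_{B_i}e(f).$$
Restriction $H_j\to H_{j+1}$ is a contraction. Moreover,
$$\sup_{B_{j+1}}|\nabla f|^2+\operatorname{avg}_{B_j}|\nabla f|^2\le C\|f\|_j^2,\qquad\|f\|_{j+1}^2\le C\operatorname{avg}_{B_j}|\nabla f|^2.\tag{5.3}$$

To prove this, let $G$ be the Dirichlet Green function of $\frac34B_j$, and put $\Psi=|\nabla f|^2+2\int G(\cdot,z)e(f)(z)\,dz$. Then $\Psi\ge|\nabla f|^2$ and $\Delta\Psi=-2\kappa|\nabla f|^2$. Harnack's inequality and $G\le Cd^{2-n}$ give
$$\sup_{B_{j+1}}|\nabla f|^2\le C\Psi(q)\le C\|f\|_j^2.$$
The Poincaré inequality then bounds the average on $B_j$. Conversely, $G(q,\cdot)\ge cd^{2-n}$ on $B_{j+1}$, and $\Psi\le C\sup_{\frac34B_j}|\nabla f|^2$. This proves (5.3).

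Let $U\subset H_j$ have dimension $n-1$. By (5.3), the trace on $U$ of $\|\cdot\|_j^2-\|\cdot\|_{j+1}^2$, relative to $\|\cdot\|_j^2$, is at least $c\,s_{n-1}(B_j)-C\kappa r_j^2$. By (4.3), for a dimensional integer $l$,
$$\delta_{j+l}\le\tfrac12\delta_j+Cs_{n-1}(B_j).$$
Summing these inequalities gives $\sum_{j\le i<j'}s_{n-1}(B_i)\ge c(t_{j'}-t_j)-C\theta$. Taking determinants, we conclude that
$$H_j\to H_{j'}\text{ multiplies $(n-1)$-volumes by at most }Ce^{-c(t_{j'}-t_j)}.\tag{5.4}$$
Fix a dimensional $T\ge2$ such that this bound is at most $1/100$ whenever $t_{j'}-t_j\ge T-1$.

**Step 3. The average loss.** Fix a packing $\{B(q,\rho_q)\}$ of $B$. Let $\nu$ put mass $m(B(q,\rho_q))$ at each center $q$. Let $j(q)$ be the largest $j$ with $r_j\ge\rho_q$.

For each $j\ge0$, choose a maximal $r_j$-separated subset of $B$. At each of its points $y$, choose an $(n-2)$-dimensional space with energy at most $2s(y,4r_j)$ on $B(y,4r_j)$. Let $u_y$ be a normalized basis. Assign each center $q$ to a nearest $y$, and call the corresponding space $V_j(q)$.

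For $j\le j(q)$, let $j^+=j^+(q)$ be the largest index at most $j(q)$ with $t_{j^+}\le t_j+3T$. Define
$$a_j(q)=\sup\big\{1-\|f\|_{j^+}^2:f\in V_j(q),\ \|f\|_j=1\big\}.$$
Put $a_j(q)=0$ for $j>j(q)$. By (5.3),
$$a_j(q)\le C\sum_{j\le i<j^+}r_i^{2-n}\int_{B(q,r_i)}e(u_y).$$

Fix $j$, $y$ and $z\in B(y,4r_j)$. For $i\ge j$, let $F_i$ be the set of centers $q\in B(z,r_i)$ that are assigned to $y$ and satisfy $i<j^+(q)$. These centers have $\rho_q\le r_i$. So (H) gives
$$r_i^{2-n}\nu(F_i)\le CK\delta(z,4\lambda r_i).$$
Let $i_*$ be the last index with $F_{i_*}\neq\emptyset$, if there is one, and take $q_*\in F_{i_*}$. By Lemma 2.1,
$$\sum_{i\ge j}r_i^{2-n}\nu(F_i)\le CK\sum_{i=j}^{i_*}\delta(q_*,8\lambda r_i)\le CK(3T+C\theta)\le CK .$$

By Fubini, the $\nu$-integral of $a_j$ over the centers assigned to $y$ is at most $CKr_j^{n-2}s(y,4r_j)$. These centers satisfy $\delta_j(q)\le C\delta(y,4r_j)$. Also $\delta(y,4r_j)s(y,4r_j)\le C\delta(y',8r_j)s(y',8r_j)$ for $y'\in B(y,r_j/2)$. Thus (5.1) yields
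$$\int\sum_j\delta_j(q)\,a_j(q)\,d\nu(q)\le C_K\theta^2 .$$
Call $q$ *good* if $\sum_j\delta_ja_j\le a_*(n-2)/2$. For small $\theta$, the other centers have total mass at most $C_K\theta^2\le\theta$.

**Step 4. Nondegeneracy at good centers.** Fix a chart $x$ of size $C\theta$ on $100B$, with span $X$. We claim that for each good $q$, some map $u$ consisting of $n-2$ components of $x$ satisfies
$$\operatorname{avg}_{B(q,t)}A_u\ge cI\qquad(\rho_q\le t\le10).\tag{5.5}$$
The constant $c$ does not depend on $K$.

By (5.3), $\|f\|_{j+1}^2\ge(1-CE(X,B_j))\|f\|_j^2$ on $X$. Lemma 3.3(a) therefore gives
$$\|f\|_j\ge ce^{-Ct_j}\|f\|_0\qquad(f\in X).\tag{5.6}$$
It suffices to find an $(n-2)$-dimensional subspace of $X$ on which $\|f\|_{j(q)}\ge c\|f\|_0$. Indeed, by (5.3), $\operatorname{avg}_{B(q,2r_{j(q)})}A_x$ then has $n-2$ eigenvalues at least $c$. So one of its principal minors of order $n-2$ is at least $c$. Now (5.5) follows from $A_x\le CI$, (3.2) and (3.3).

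If $t_{j(q)}<2$, the subspace is provided by (5.6). Otherwise let $N$ be the largest integer with $NT+1\le t_{j(q)}$. For $0\le i\le N$, the indices $j$ with $iT\le t_j<iT+1$ have $\sum\delta_j\ge\frac12$. Among them choose $j_i$ minimizing $a_j$. Then $\sum_ia_{j_i}\le a_*(n-2)$.

Put $j_{N+1}=j(q)$. We have $j_i^+\ge j_{\min(i+2,N+1)}$ for every $i\le N$. By (5.4), Lemma 5.3 applies to the spaces $H_{j_i}$. It gives
$$\|f\|_{j(q)}\ge\tfrac12\|f\|_{j_0}\qquad(f\in V_{j_0}(q)).$$

Let $f_\alpha$ be an orthonormal basis of this space for $\|\cdot\|_{j_0}$. Note that $j(q)-j_0\ge c/\theta$. By (5.3) and Lemma 3.2(b), with a small dimensional $\tau$, there are $\ell_\alpha\in X$ such that
$$\|\ell_\alpha\|_{j_0}\le C,\qquad\|f_\alpha-\ell_\alpha\|_{j(q)}\le\frac1{4n}.$$
Since $t_{j_0}<1$, (5.6) gives $\|\ell_\alpha\|_0\le C$. The span of the $\ell_\alpha$ is the required subspace.

**Step 5. Summation.** Fix one of the finitely many maps $u$. Let $\mathcal G$ be the set of good centers at which it satisfies (5.5), and assume $\mathcal G\neq\emptyset$. Apply Proposition 4.2 with
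$$\rho(y)=\sigma\min_{q\in\mathcal G}\big(\rho_q+d(y,q)\big),$$
where $\sigma$ is a small dimensional constant. Take $\psi$ equal to $1$ on $2B$ and supported in $3B$. The hypotheses follow from (5.5), Lemma 3.3(a) and (3.3).

The balls indexed by $W_\partial$ have radius at least $c$, so they contribute at most $C\theta$. We have $|\int\psi\,\mathcal K_u|\le C\theta$ by (4.1), and $\int_U(e(u)+\kappa)\le C\theta$. Hence $\sum_Wm(B_y)\le C\theta$.

For $q\in\mathcal G$, disjointness of the packing shows that $\rho$ is comparable to $\rho_q$ on $B(q,\lambda\rho_q/2)$. Lemmas 3.5 and 2.1 give $m(B(q,\rho_q))\le Cm(B_y)$ for a nearby $y\in W$ of comparable radius. Each $y$ is used boundedly often. So $\nu(\mathcal G)\le C\theta$.

Summing over $u$ and adding the centers that are not good gives $\nu(B)\le C\theta$. ∎

## 6. Proof of Theorem A

By volume convergence [Co, CC] it suffices to treat smooth manifolds. After rescaling and covering, we may assume that $\kappa$ is as small as we wish, depending on $n$ and $\mathrm v$. Constants may now depend on $\mathrm v$. We must show that $\int_{B(p,1)}\delta(y,t)\,dy\le Ct^2$ for small $t$.

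An *$\epsilon$-splitting* on a ball of radius $r$ is a harmonic map with $|\nabla u|\le1+\epsilon$, $\operatorname{avg}|A_u-I|\le\epsilon$ and $r^2\operatorname{avg}|\nabla^2u|^2\le\epsilon$. By (3.1), its energy $E$ on the half ball is at most $C(\epsilon+\kappa r^2)$.

We use the following case $k=n-2$ of the neck decomposition, neck structure and nondegeneration theorems [CJN, §§2, 8, 9].

**Neck theorem (Cheeger–Jiang–Naber).** Let $\eta,\epsilon>0$, and let $\kappa$ be sufficiently small. Then $B(p,1)$ is covered, up to a null set, by balls $B(q_b,R_b)$ and sets $\mathcal N_a\cap B(q_a,R_a)$, with
$$\sum R_a^{n-2}+\sum R_b^{n-2}\le C(n,\mathrm v,\eta,\epsilon).$$
Each $B(q_b,2R_b)$ is $4\eta R_b$-close to a vertex ball in a cone splitting off $\mathbb R^{n-1}$. Each neck has the form
$$\mathcal N_a=B(q_a,2R_a)\setminus\bigcup_{q\in\mathcal C}\bar B(q,r_q),$$
where $\mathcal C\ni q_a$ is closed and $r_q>0$ is $\frac1{10}$-Lipschitz. Let $\mu$ give mass $r_q^{n-2}$ to each $q\in\mathcal C$. Whenever $q\in\mathcal C$, $r\ge r_q$ and $B(q,2r)\subset B(q_a,2R_a)$, the following hold.

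- **(N1)** $B(q,2r)$ is $\epsilon r$-close to a vertex ball in $\mathbb R^{n-2}\times C(S^1_\beta)$, where $c(n,\mathrm v)\le\beta\le2\pi-c(\eta)$. The part of the axis in $B(q,r)$ lies within $10^{-10}r$ of $\mathcal C$.
- **(N2)** $C(n)^{-1}r^{n-2}\le\mu(B(q,r))\le C(n)r^{n-2}$.
- **(N3)** Suppose also that $B(q,4r)\subset B(q_a,2R_a)$. Then there are an $\epsilon$-splitting $u:B(q,r)\to\mathbb R^{n-2}$ and a set $\mathcal G\subset\mathcal C\cap B(q,r/2)$ with $\mu(B(q,r/2)\setminus\mathcal G)\le\epsilon r^{n-2}$. The map $u$ is an $\epsilon$-splitting on $B(q',s)$ for all $q'\in\mathcal G$ and $r_{q'}\le s\le r/4$.

It suffices to show that each piece of radius $R$ contributes at most $Ct^2R^{n-2}$. This is trivial if $t\ge cR$.

Noncollapsed limits have no codimension-one singularities [CC]. So we can fix $\eta(n,\mathrm v)$ such that Theorem 5.1 applies to balls of radius $cR_b$ centered in $B(q_b,R_b)$. This handles those pieces.

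Fix a neck $\mathcal N=\mathcal N_a$. Put $d(y)=d(y,\mathcal C)$, and let $q_y$ be a nearest center. For $y\in\mathcal N$ we have $r_{q_y}<d(y)$. Call $(q,R)$ *admissible* if $q\in\mathcal C$, $R\ge r_q$ and $B(q,10^4R)\subset B(q_a,2R_a)$. For fixed $t$, put
$$\mathcal A=\sup_{(q,R)\text{ admissible}}t^{-2}R^{2-n}\int_{\mathcal N\cap B(q,R)}\delta(y,t)\,dy<\infty .$$
We will show that
$$\mathcal A\le C+C\epsilon\mathcal A,\tag{6.1}$$
with $C$ independent of $\epsilon$. For small $\epsilon$ this gives $\mathcal A\le C$.

That bound finishes the proof. The points of $\mathcal N\cap B(q_a,R_a)$ with $d(y)\le10^{-6}R_a$ lie in boundedly many admissible balls. By (N1), the remaining points lie in boundedly many balls of radius $cR_a$ to which Theorem 5.1 applies.

To prove (6.1), fix an admissible pair and rescale to $R=1$. Take $u$ and $\mathcal G$ from (N3) with $r=1000$, and replace $\mathcal G$ by $\mathcal G\cap B(q,4)$. We divide $\mathcal N\cap B(q,1)$ into three parts, using a small constant $\sigma=\sigma(n,\mathrm v)$ that is chosen before $\epsilon$.

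**Points with $d(y,\mathcal G)>3d(y)$.** The ball $B(q_y,2d(y))$ misses $\mathcal G$. By Vitali's lemma, (N2) and (N3), these points are covered by balls $B(q_i,R_i)$ with $R_i\ge r_{q_i}$ and $\sum R_i^{n-2}\le C\epsilon$. These balls are admissible, so this part contributes at most $C\epsilon\mathcal At^2$.

**Points with $d(y)\le10t/\sigma$.** By Vitali's lemma and (N2), this set has volume at most $Ct^2$.

**The remaining points.** Let $\chi$ be a cutoff equal to $1$ on $[0,6]$ and to $0$ on $[7,\infty)$. Put
$$\tilde d(y)=\min_{q'\in\mathcal G}\big(d(y,q')+r_{q'}\big),\qquad\psi=\chi(\tilde d/d)\,\chi(\tilde d),\qquad\rho=\sigma\tilde d .$$
At the remaining points $\tilde d\le5d\le5$, so $\psi=1$ there.

On $\operatorname{supp}\psi$ we have $d\le\tilde d\le7d$. If $q'$ attains $\tilde d(y)$, then (N1) and (N3) apply on $B(q',4\tilde d(y))$, and $y$ has distance at least $d(y)/2$ from the axis. So for small $\sigma$, and then small $\epsilon$, the hypotheses of Proposition 4.2 hold with $a=\frac12$. Also $\int_U(e(u)+\kappa)\le C$.

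We claim that
$$\sum_{W_\partial}\rho(y)^{n-2}\le C,\qquad\Big|\int\psi\,\mathcal K_u\Big|\le C.\tag{6.2}$$
Granting this, Proposition 4.2 gives $\sum_Wm(B_y)\le C$. The remaining points are covered by balls $\frac14B_y$ with $\rho(y)\ge2t$. By Theorem 5.1 they contribute at most $Ct^2$, which proves (6.1).

*The first bound in (6.2).* Each $y\in W_\partial$ has $\tilde d(y)\ge5$ or $\tilde d(y)\ge5d(y)$. There are boundedly many points of the first kind.

For the second kind, $3d(y)\le\tilde d\le9d(y)$ on $B(q_y,d(y))$. These balls therefore have bounded overlap, and they lie in $B(q,30)$. Each has $\mu$-measure at least $c\,d(y)^{n-2}$. This follows from (N2), or from the atom at $q_y$ if $d(y)<r_{q_y}$. Summing proves the bound.

*The second bound in (6.2).* We construct one frame near all of $\operatorname{supp}\psi$. Below, $o(1)$ refers to $\epsilon,\kappa\to0$ with $\sigma$ fixed.

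In a limit cone from (N1), parallel gradient fields are tangent to $\mathbb R^{n-2}$, because the holonomy about the axis is nontrivial. So $u$ converges to coordinates on that factor. Let $\ell_y$ be the distance to the axis in the model at $y\in W$.

Complete $u$ to a chart $x_y=(u,z_y,z_y')$ of size $o(1)$ on $\Lambda B_y$, with $z_y$ approximating the affine Taylor polynomial of $\ell_y$ at $y$. Then
$$|z_y-\ell_y|\le(C\sigma+o(1))\rho(y).$$
If $B_y$ meets $B_{y'}$, then $|\ell_y-\ell_{y'}|=o(\rho(y))$ on $4B_y$. Indeed, in any limit both functions are the distance to the singular set. By the gradient estimate and Lemma 3.3(b), on $B_y$ we have
$$dz_{y'}=dz_y+\sum_a c_a\,dx_y^a,\qquad|c|\le C\sigma+o(1)\le\tfrac12 .$$

Let $\varphi_y$ be a smooth partition of unity near $\operatorname{supp}\psi$, subordinate to the balls $B_y$, with $|\nabla\varphi_y|\le C/\rho(y)$. Put $\xi=\sum\varphi_y\,dz_y$. On $B_y\cap\operatorname{supp}\psi$, the restriction of $\xi$ to $\ker du$ has norm at least $\frac12|A_{x_y}^{-1}|^{-1/2}$.

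Let $N_1$ be the unit vector dual to this restriction. It determines $N_2$ up to sign, so $Z$ is defined near all of $\operatorname{supp}\psi$. On $B_y\cap\operatorname{supp}\psi$,
$$|Z|\le C(1+|A_{x_y}^{-1}|)^N\big(|\nabla\xi|+|\nabla^2u|\big).$$
By Lemma 3.3(c), the integral of $|Z|$ over this set is at most $C\rho(y)^{n-1}$. Hence
$$\Big|\int\psi\,\mathcal K_u\Big|=\Big|\int\langle\nabla\psi,Z\rangle\Big|\le C\sum_{W_\partial}\rho(y)^{n-2}\le C.$$
This proves (6.2) and Theorem A. ∎

## 7. Proof of Theorem B, and sharpness

Lemma 2.1 passes to limit spaces by volume convergence. With $\kappa=n-1$, Theorem A says that $\int_{B(p,1)}\delta(y,r)\,dy\le Cr^2$.

**Part (3).** We have
$$\lim_{r\to0}r^{-2}\Big(1-\frac{\operatorname{Vol}B(y,r)}{\operatorname{Vol}_{-1}(r)}\Big)=\frac{\operatorname{Scal}(y)+n(n-1)}{6(n+2)}.$$
Apply Fatou's lemma, and use $|\operatorname{Ric}|\le\operatorname{Scal}+C(n)$.

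**Part (2).** If $d(y,z)\le r$, then $1-\Theta(y)\le C\delta(z,2r)$. For $F_a=\{1-\Theta>a\}\cap B(p,\frac12)$ and $r\le\frac12$, this gives
$$\int_0^1\operatorname{Vol}T_r(F_a)\,da\le Cr^2.$$
Also $\mathcal H^{n-2}(F_a)\le C\liminf_{r\to0}r^{-2}\operatorname{Vol}T_r(F_a)$. Fatou's lemma proves the first assertion.

By [CC], at $\mathcal H^{n-2}$-almost every $y$ some tangent cone is $\mathbb R^{n-2}\times C(S^1_{2\pi\Theta(y)})$. Its unit ball is within $C(1-\Theta(y))$ of the Euclidean one. So $1-\Theta\ge c\eta$ almost everywhere on $\mathcal S^{n-2}_\eta$, which gives the second assertion.

**Part (1)** requires converting volume deficits into GH distances almost linearly.

**Lemma 7.1.** For $\varepsilon\in(0,\frac1{10})$ there are $\theta_1,C>0$, depending on $n$ and $\varepsilon$, with the following property. If $r\le1$ and $\delta(p,R)\le\theta_1R^2$ for all $R\in[r,\Lambda]$, then $B(p,r)$ is $Cr^{3-2\varepsilon}$-close to the Euclidean $r$-ball.

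*Proof.* We may assume $r$ is small. Write $B_R=B(p,R)$. Take a chart $x$ of size $C\theta_1$ on $B_4$, with $x(p)=0$, span $X$ and Gram matrix $A$. Iterating Lemma 3.2(c) gives
$$E(X,B_R)\le C\theta_1R^{2-\varepsilon}\qquad(r\le R\le1).$$
By (3.3), $x$ itself is a chart of small size on each of these balls. By (3.1), $R^2\operatorname{avg}_{B_R}|\Delta A|\le CR^{2-\varepsilon}$.

Let $\beta(R)=\min_\ell\operatorname{avg}_{B_R}|A-\ell\circ x|$, over affine maps $\ell$ into symmetric matrices. On $B_R$, the function $A-\ell\circ x$ differs from its harmonic replacement by at most $CR^{2-\varepsilon}$ in mean. So Lemma 3.2(b) gives
$$\beta(\tau R)\le C(n)\tau^2\beta(R)+C_\tau R^{2-\varepsilon}.$$
Hence $\beta(R)\le CR^{2-\varepsilon}$. The slopes of successive minimizers differ by at most $CR^{1-\varepsilon}$, so they stay bounded.

Put $\zeta=r^{2-\varepsilon}$ and $U=A-\ell\circ x$, where $\ell$ is the minimizer at radius $100r$. Since $\Delta U\ge-C\kappa I$, we have $U\le C\zeta I$ on $B_{20r}$. On that ball, Green's representation gives
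$$|U(q)|\le C\zeta+C\sum_{t=20r\cdot2^{-j},\ j\ge0}t^2\operatorname{avg}_{B(q,t)}|\Delta A| .$$
The term at scale $t$ is at most $C\zeta$, by Lemma 3.3(a). Its mean is at most $C\zeta(t/r)^2$. Thus $U=O(\zeta)$ in every averaged $L^P$ norm.

A quadratic change of coordinates turns the smooth inverse metric $\ell$ into $I+O(r^2)$. The new coordinate map $w$ is $(1+C\zeta)$-Lipschitz. By Lemma 3.3(c), the metric in these coordinates is $I+O(\zeta)$ in averaged $L^P$, for $P=2n/\varepsilon$.

For $a,b\in B_{2r}$, translate the coordinate segment from $a$ to $b$ by vectors of length at most $\zeta r$. By Hölder's inequality, some translate has length at most $|w(a)-w(b)|+Cr\zeta^{1-n/P}$. By Morrey's inequality applied to distance functions, its endpoints are within $Cr\zeta^{1-n/P}$ of $a$ and $b$. So $w$ distorts distances by at most $Cr^{3-2\varepsilon}$. Finally, $w(B_{2r})$ contains the Euclidean $r$-ball. ∎

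To prove (1), put $R_0=C_1r\eta^{-1/(2-2\varepsilon)}$, with $C_1$ large. We may assume $4\Lambda R_0\le1$, since otherwise the bound below is trivial.

Let $y\in\mathcal S^{n-2}_{\eta,r}$. Apply Lemma 7.1 at scale $R_0$, on the approximating manifolds if necessary. It gives some $R\in[r,\Lambda R_0]$ with $\delta(y,R)\ge c(R/R_0)^2$. By Lemma 2.1, $T_r(\mathcal S^{n-2}_{\eta,r})$ is therefore covered by the sets
$$\{\delta(\cdot,R)\ge c(R/R_0)^2\},\qquad R\in[r,4\Lambda R_0]\text{ dyadic}.$$
By Theorem A, each has volume at most $CR_0^2$ in $B(p,1)$. The total is at most
$$Cr^2\eta^{-1/(1-\varepsilon)}\log(2/\eta).$$
Since $\varepsilon$ is arbitrary, (1) follows. ∎

**Sharpness.** Let $\Sigma$ be $\mathbb C$ with the metric $\prod_{i=1}^N|z-z_i|^{-1/(5N)}|dz|^2$, where the $z_i$ are distinct and close to $0$. It is a limit of smooth nonnegatively curved surfaces. It has asymptotic volume ratio $9/10$, and $N$ cone points with angle defect $\alpha=\pi/(5N)$. Put $Y=\mathbb R^{n-2}\times\Sigma$.

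We check that every singular point $y$ lies in $\mathcal S^{n-2}_{c/N}$. Suppose that, after scaling, $B(y,1)$ is $\eta$-close to a vertex ball in $\mathbb R^{n-1}\times C(Z)$. For a unit vector $e\in\mathbb R^{n-1}$, let $a,b$ correspond to $\pm e/2$. Then for all $q\in B(y,1)$,
$$d(q,a)^2+d(q,b)^2\ge2d(q,y)^2+d(a,y)^2+d(b,y)^2-C\eta .$$
Let $a',b'$ be the $\Sigma$-components of the initial vectors of segments from $y$ to $a,b$, parametrized on $[0,1]$. They make an angle at most $\pi-\alpha/2$.

By volume comparison, every arc of length $\pi/2$ of directions in $\Sigma$ contains the direction of a ray. Take $q$ at distance $\frac12$ along a ray within angle $\pi/4$ of $a'+b'$. Hinge comparison gives
$$(|a'|+|b'|)\sin(\alpha/4)\le C\eta.$$
If $\eta\le c\alpha$, this places $n-1$ almost orthogonal directions close to $\mathbb R^{n-2}$, which is impossible.

Thus, for $\eta=c/N$ and small $r$,
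$$\mathcal H^{n-2}\big(\mathcal S^{n-2}_\eta\cap B(p,\tfrac12)\big)\ge c\eta^{-1},\qquad\operatorname{Vol}\big(T_r(\mathcal S^{n-2}_{\eta,r})\cap B(p,\tfrac12)\big)\ge c\eta^{-1}r^2 .$$
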